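\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title{Critical Values of the Signature and the Failure of the Sard Conjecture.\\
Valeurs Critiques de la Signature et Contre-exemples \`a la Conjecture de Sard.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The signature of order $N$ maps the Cameron-Martin space onto the free nilpotent group of step $N$ over $\R^d$. The Sard conjecture of sub-Riemannian geometry predicts that its critical values form a null set. We show that they contain an open set whenever $d\geq 6$ and $N\geq 4$.

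We also give an explicit Carnot group, and a polynomial distribution of corank one in $\R^7$, for which almost every point is a critical value of the endpoint map. The singular paths that we construct are infinitely differentiable.
\end{abstract}

\begin{abstract}
La signature d'ordre $N$ envoie l'espace de Cameron-Martin sur le groupe nilpotent libre de pas $N$ sur $\R^d$. Selon la conjecture de Sard, ses valeurs critiques forment un ensemble n\'egligeable. Nous montrons qu'elles contiennent un ouvert d\`es que $d\geq 6$ et $N\geq 4$. Nous donnons aussi un groupe de Carnot explicite, et une distribution polynomiale de corang un dans $\R^7$, pour lesquels presque tout point est une valeur critique.
\end{abstract}

\section{Introduction}

In Lyons' theory \cite{Ly}, a path $\gamma$ in $\R^d$ acts on differential equations through its signature
\[
S_N(\gamma)=\Big(1,\int_{0<t_1<1}d\gamma_{t_1},\ \dots,\ \int_{0<t_1<\dots<t_N<1}d\gamma_{t_1}\otimes\dots\otimes d\gamma_{t_N}\Big),
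\]
an element of the free nilpotent group $G^N(\R^d)$. Friz and Victoir \cite{FV} treat Brownian motion and its area as one path in $G^2(\R^d)$. They describe its support and its large deviations by the signatures of paths in the Cameron-Martin space $W^{1,2}$.

Finer information on the law depends on the \textit{differential} of the map $S_N:W^{1,2}\to G^N(\R^d)$. Call a path \textit{singular} if this differential is not onto there, and call its signature a \textit{critical value}. The criterion for positivity of densities \cite{BL} and Bismut's small time asymptotics \cite{Bi} both require paths which are not singular. Malliavin's proof of H\"ormander's theorem \cite{Ma} says, in effect, that a Brownian path is almost surely not singular. The deterministic counterpart would be that almost no point is a critical value. This does not follow from Sard's theorem, which fails in infinite dimension \cite{Ku}.

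The same question can be asked for the endpoint map of any bracket generating distribution. The expected answer, that the critical values form a null set, is the \textit{Sard conjecture}; see \cite[Section 10.2]{Mo}, \cite{RT}, \cite{Ag2}. It holds for Carnot groups of step two \cite{AGL,LM}, for some groups of small rank and step \cite{LM,BV}, for filiform groups \cite{BNV}, and for analytic distributions in dimension three, in a strong form \cite{BFPR}. It holds for analytic distributions of corank one under a hypothesis on the abnormal foliation, called splittability \cite{BPR}. In Carnot groups it holds if one allows only piecewise analytic controls with a large radius of convergence \cite{LRT}. To our knowledge no counterexample was known, even among smooth distributions.

\bigskip

We show that the conjecture is false. Our results are the following.

\bigskip

(a) For all $d\geq 6$ and $N\geq 4$, the critical values of $S_N$ contain a nonempty open subset of $G^N(\R^d)$ (Theorem \ref{main}).

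\bigskip

(b) There is an explicit Carnot group of rank $6$, step $7$ and dimension $30$ in which every point outside a proper algebraic subset is a critical value (Theorem \ref{explicit}). The proof is elementary and independent of that of (a).

\bigskip

(c) There is a polynomial, bracket generating distribution of corank one in $\R^7$ for which almost every point is joined to the origin by a singular curve (Theorem \ref{corank}). So the conclusion of \cite{BPR} fails without an extra hypothesis.

\bigskip

(d) In these examples the associated diffusion at time $1$ is a critical value with positive probability in case (a), and almost surely in cases (b) and (c) (Corollary \ref{bm}).

\bigskip

The mechanism is as follows. We use paths which run inside the complex leaves of a divergence free polynomial vector field on $\C^3$. Such paths are singular. The leaves have real dimension two, so a path can choose which cycles to follow. We arrange that an open set of points can reach the origin, in finite length, after infinitely many choices made at geometrically decreasing scales. These choices then play the role of digits in an expansion of the signature.

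Several ideas are borrowed. Critical values given by digit expansions go back to Kupka \cite{Ku}. The analysis of \cite{BPR} points to abnormal leaves of dimension at least two, and Hakavuori \cite{Ha} showed that singular curves in Carnot groups can carry arbitrary polynomial dynamics. The covering property in Lemma \ref{cover} is that of a blender \cite{BD}. Robust dynamics near foliations with a dense affine holonomy group appear in the work of Loray and Rebelo \cite{LR}. Proposition \ref{livsic} is a statement of Liv\v{s}ic type \cite{Li}.

We do not settle the cases $N=3$ or $d\leq 5$. Nor do we settle the version of the conjecture for length minimizing singular curves, whose endpoints are known to form a nowhere dense set \cite{Ag1}.

The letter $C$ denotes a constant whose value is unimportant.

\section{Singular Paths}

\subsection{Free Nilpotent Lie Group of step $N$}

Write $G=G^N(\R^d)$, let $\g=\g_1\oplus\dots\oplus\g_N$ be its Lie algebra, and let $\delta_r$ be its dilations. We use the following standard facts \cite[Chapter 7]{FVb}. The map $S_N$ is onto. It depends only on the increments of the path and is invariant under time change. It sends concatenation to product and reversal to inverse, and $S_N(r\gamma)=\delta_rS_N(\gamma)$.

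Put $\g'=\g_2\oplus\dots\oplus\g_N$ and $\g''=[\g',\g']$. The group $G'=\exp\g'$ consists of the signatures of loops.

\begin{lemma}\label{subgroup}
A subgroup $K$ of $G$ which is invariant under all $\delta_r$, $r>0$, equals $\exp\mathfrak k$ for a graded subalgebra $\mathfrak k$. The same holds in any Carnot group or graded vector space.
\end{lemma}

\begin{proof}
The curve $r\mapsto\delta_rk$ joins $k$ to the identity within $K$. An arcwise connected subgroup of a Lie group is a connected Lie subgroup \cite{Ya}, so $K=\exp\mathfrak k$ by nilpotency. The subalgebra $\mathfrak k$ is invariant under dilations, hence graded.
\end{proof}

\subsection{Line Integrals}

The \textit{degree} of a polynomial one-form counts the differential, so that $x_1dx_2$ has degree $2$. If $\theta$ has degree at most $N$, the shuffle formula shows that $\int_{a+\gamma}\theta$ is a polynomial in $a\in\R^d$ and $S_N(\gamma)$.

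Let $\mathcal W=\mathcal W_2\oplus\dots\oplus\mathcal W_N$ be the space of real one-forms of degree at most $N$, modulo exact forms. Integration along a loop is a linear functional on $\mathcal W$, which we call the \textit{periods} of the loop. Loops based at $0$ thus give a homomorphism $I:G'\to\mathcal W^*$ which commutes with dilations. The next lemma is the classical description of the free metabelian Lie algebra.

\begin{lemma}\label{metab}
The map $I$ is onto and its kernel is $\exp\g''$.
\end{lemma}

\begin{proof}
The image is a linear subspace by Lemma \ref{subgroup}. It is all of $\mathcal W^*$, because a form whose integral vanishes on all loops is exact. The kernel contains $\exp\g''$, so it remains to show $\dim\g'/\g''\leq\dim\mathcal W$.

Let $\ell$ be a functional on $\g_j$ which vanishes on $\g''\cap\g_j$. The operators $\mathrm{ad}_x$, $x\in\g_1$, commute on $\g'/\g''$. Hence the two-form $(e,e')\mapsto\ell(\mathrm{ad}_x^{j-2}[e,e'])$ determines $\ell$, and it is closed by the Jacobi identity. Closed two-forms with coefficients homogeneous of degree $j-2$ form a space isomorphic to $\mathcal W_j$.
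\end{proof}

\bigskip

By translation, every element of $\mathcal W^*$ is also the periods of a loop based at any prescribed point.

\begin{lemma}\label{singular}
Let $\beta$ be a real one-form of degree at most $N$ which is not closed. If $d\beta(\dot\gamma,\cdot)=0$ along $a+\gamma$, then $\gamma$ is singular for $S_N$. It is also singular for any map $\gamma\mapsto(\gamma_1,\int_\gamma\theta_1,\dots,\int_\gamma\theta_l)$ such that $\beta(a+\cdot)$ is a combination of the $\theta_i$ and an exact form.
\end{lemma}

\begin{proof}
Write $\int_{a+\gamma}\beta=F(S_N(\gamma))$ and let $x:G\to\R^d$ be the first level. The derivative of this integral in a direction $\eta\in W^{1,2}$ is
\[
\int_0^1d\beta(\eta_t,\dot\gamma_t)\,dt+\beta_{a+\gamma_1}(\eta_1)=\beta_{a+\gamma_1}(\eta_1).
\]
So the covector $dF-\beta_{a+\gamma_1}\circ dx$ annihilates the image of $dS_N(\gamma)$. It is not zero: on a coset $G'g$ the function $x$ is constant, while $F(kg)=F(k)+F(g)$ and $F$ is a nontrivial homomorphism on $G'$. The second claim is proved in the same way, since some $\theta_i$ has a nonzero coefficient.
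\end{proof}

\subsection{Characteristic Paths}

Identify $\R^6$ with $\C^3$, with coordinates $(u,v,y)$ or $(x_1,x_2,x_3)$. A closed holomorphic polynomial two-form $\omega$ can be written $\omega=i_V(du\wedge dv\wedge dy)$ for a unique vector field $V$, which is divergence free.

\begin{definition}
A path $\gamma:[0,1]\to\C^3$ is characteristic for $\omega$ if it is $C^\infty$, all its derivatives vanish at $0$ and $1$, and $\omega(\dot\gamma,\cdot)=0$.
\end{definition}

Where $V\neq0$, the last condition says that $\dot\gamma\in\C V$, so that $\gamma$ runs inside a complex \textit{leaf} of $V$. Characteristic paths can be reversed and concatenated. Any piecewise smooth path in a leaf becomes characteristic after a time change. If $\omega=d\beta\neq0$, then Lemma \ref{singular} applies to characteristic paths with the form $\mathrm{Re}\,\beta$.

\begin{lemma}\label{concat}
Let $\gamma^0,\gamma^1,\dots$ be smooth arcs in leaves, each starting where the previous one ends. Suppose that $\|\gamma^k\|_{C^l}\leq C_lr^k$ for all $k,l$ and some $r<1$. Then their concatenation, suitably parametrized, is a characteristic path ending at $0$.
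\end{lemma}

\begin{proof}
Run through $\gamma^k$ in a time proportional to $(k+1)^{-2}$, using a fixed smooth time change which is flat at both ends. The $l$-th derivative on this interval is $O((k+1)^{2l}r^k)$, which tends to $0$.
\end{proof}

\section{An Explicit Counterexample}

\subsection{Definition of the Group}

Let $\kappa=1+i\sqrt2$ and
\[
A=\kappa u^2,\qquad B=u^2+\kappa uv+v^2,\qquad D=3\kappa u+2v,\qquad \alpha=B\,du-A\,dv.
\]
Then $d\alpha=D\,dv\wedge du$. The partial derivatives of $\alpha$ are
\[
\alpha_u=(2u+\kappa v)du-2\kappa u\,dv,\qquad\alpha_v=(\kappa u+2v)du.
\]
Consider the twelve holomorphic forms
\begin{equation}\label{twelve}
\theta_k=u^{k-2}v\,du\quad(2\leq k\leq7),\qquad\alpha,\quad y\alpha,\quad y\alpha_u,\quad y\alpha_v,\quad y\,du,\quad y\,dv.
\end{equation}
They are homogeneous and independent modulo exact forms. Modulo exact forms, their span is invariant under translation.

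Hence the signatures of loops along which all twelve integrals vanish form a normal, dilation invariant subgroup of $G^7(\R^6)$. The quotient $H$ is a Carnot group of rank $6$ and step $7$. By Lemma \ref{metab} it is identified with $\C^3\times\C^{12}$, and its endpoint map $S_H$ sends $\gamma$ to $\gamma_1$ together with the integrals of (\ref{twelve}) along $\gamma$.

For $c=(c_4,\dots,c_7)\in\C^4$ put
\[
p(u)=\sum c_ku^{k-2},\qquad\beta_c=y\alpha+\sum c_k\theta_k.
\]
In this section, sums involving $c_k$ run over $4\leq k\leq7$. The leaves of $d\beta_c$ are those of
\[
V=A\,\partial_u+B\,\partial_v-(yD+p)\,\partial_y.
\]

\subsection{Some Identities along the Leaves}

\begin{lemma}\label{identities}
We have $\sigma_i(V)=V(F_i)$ for $1\leq i\leq 7$, where
\begin{align*}
\sigma_1&=\alpha, & F_1&=0,\\
\sigma_2&=y\alpha, & F_2&=0,\\
\sigma_3&=y\alpha_v, & F_3&=-Ay-\textstyle\int_0^up,\\
\sigma_4&=y\alpha_u+\textstyle\sum(k-2)c_k\theta_{k-1}, & F_4&=By+pv,\\
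\sigma_5&=4(1+\kappa^2)y\,du-\textstyle\sum kc_k\theta_{k-2}, & F_5&=-yf-\textstyle\sum c_kf_k,\\
\sigma_6&=\kappa y\,dv-(2+\kappa^2)y\,du+\textstyle\sum c_k\theta_{k-2}, & F_6&=\tfrac\kappa2\big(y(\kappa u-2v)+\textstyle\sum\frac{c_ku^{k-2}}{k-2}\big),\\
\sigma_7&=\textstyle\sum kc_k\theta_k, & F_7&=yu(u^2+v^2)+uvp,
\end{align*}
with $f=(1+2\kappa^2)u-2\kappa v+v^2/u$ and $f_k=u^{k-3}v+\frac{2\kappa}{k-2}u^{k-2}$.
\end{lemma}

\begin{proof}
The first two identities say that $\alpha(V)=0$. For a function $w$ of $(u,v)$ we have $V(yw)=y(Vw-Dw)-pw$. The others follow from this and from
\begin{gather*}
(V-D)A=-\alpha_v(V),\qquad(V-D)B=\alpha_u(V),\qquad(V-D)\big(u(u^2+v^2)\big)=0,\\
(V-D)f=-4(1+\kappa^2)A,\qquad Vf_k=u^{k-2}(f+k\kappa v),\\
(V-D)(2v-\kappa u)=(4+2\kappa^2)u^2-2B,\\
V(uvp)=pu(u^2+v^2)+Av(2p+up'),
\end{gather*}
each of which is checked by expansion.
\end{proof}

\subsection{Reaching the Origin}

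Put $\nu=e^{-\pi\kappa}$ and $R=\{u\neq0,\ u^2+v^2\neq0\}\subset\C^3$.

\begin{lemma}\label{digits}
For any $s_2,\dots,s_7\in\C$ there is a bounded sequence of integers $(m_n)$ such that $\sum_{n\geq0}m_n\nu^{kn}=s_k$ for $2\leq k\leq7$.
\end{lemma}

\begin{proof}
Let $T=\mathrm{diag}(\nu^2,\dots,\nu^7)$ and $e=(1,\dots,1)$. As a real linear map, $T$ is a contraction with the twelve distinct eigenvalues $\nu^k,\bar\nu^k$. By Vandermonde's determinant, $e,Te,\dots,T^{11}e$ is a real basis of $\C^6$. Every vector lies within a fixed distance of the lattice it generates.

Starting from $s^0=(s_k)$, we can therefore write $s^j=\ell_j+T^{12}s^{j+1}$ with $\ell_j$ in the lattice and $(s^j)$ bounded. Then $(\ell_j)$ is bounded and $s^0=\sum_jT^{12j}\ell_j$.
\end{proof}

\begin{proposition}\label{reach}
Let $a\in R$ and $s_2,\dots,s_7\in\C$ satisfy $\sum kc_ks_k=-F_7(a)$. Then there is a characteristic path for $d\beta_c$ from $a$ to $0$ along which $\int\theta_k=s_k$ for all $k$, and $\int\sigma_i=-F_i(a)$ for all $i$.
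\end{proposition}

\begin{proof}
In $R$ the leaves are described, for $\tau\in\C\setminus\pi\mathbb Z$, by
\begin{equation}\label{leaf}
u=u_0e^{-\kappa\tau},\qquad v=u\cot\tau,\qquad\frac{dy}{d\tau}=(3\kappa+2\cot\tau)y+\frac{p(u)}u.
\end{equation}
Indeed these equations say that $d/d\tau=-V/u$. Choose $u_0\neq0$ and $\tau_0$ corresponding to $a$. Since the last equation is linear, any path of $\tau$ starting at $\tau_0$ lifts to a path in the leaf through $a$.

First move $\tau$ from $\tau_0$ to $i$. Then, at stage $n=0,1,\dots$, turn $m_n$ times around the circle $|\tau-n\pi|=1$, and go straight from $n\pi+i$ to $(n+1)\pi+i$. Here $(m_n)$ is a bounded sequence of integers. During stage $n$, $|u|$ is comparable to $|\nu|^n$, and $\cot\tau$ and $\sin\tau$ are bounded.

As $\theta_k=-\kappa u^k\cot\tau\,d\tau$, the residue theorem gives
\[
\int\theta_k=s_k^0-2\pi i\kappa u_0^k\sum_nm_n\nu^{kn},
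\]
where $s_k^0$ does not depend on $(m_n)$. By Lemma \ref{digits} we can choose $(m_n)$ so that $\int\theta_k=s_k$ for all $k$.

With this choice the total integral of $\sigma_7$ is $-F_7(a)$. By Lemma \ref{identities}, the value of $F_7$ at any time is therefore minus the integral of $\sigma_7$ over the rest of the path. This is $O(|\nu|^{4n})$ during stage $n$. Hence
\[
y=\frac{(F_7-uvp)\sin^2\tau}{u^3}=O(|\nu|^n).
\]
By (\ref{leaf}), each $\tau$-derivative of $(u,v,y)$ is also $O(|\nu|^n)$, and Lemma \ref{concat} applies. Finally $v/u$ stays bounded, so every $F_i$ tends to $0$ along the path. This gives the integrals of the $\sigma_i$.
\end{proof}

\subsection{The Critical Values}

\begin{theorem}\label{explicit}
There is a proper algebraic subset of $H=\C^{15}$ outside which every point equals $S_H(\gamma)$ for a smooth singular path $\gamma$.
\end{theorem}

\begin{proof}
Let $g=S_H(\gamma)$ have first level $x$. Let $c\neq0$, and let $a$ and $b=a+x$ belong to $R$. The quantities
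\[
E_i(g,a,c)=\int_{a+\gamma}\sigma_i-F_i(b)+F_i(a),\qquad1\leq i\leq7,
\]
are regular functions on a Zariski open subset of $\C^{15}\times\C^3\times\C^4$.

\textit{If all $E_i$ vanish, then $g$ is a critical value.} Choose $(s_k')$ with $\sum kc_ks_k'=-F_7(b)$ and put $s_k=s_k'+\int_{a+\gamma}\theta_k$. Since $E_7=0$, we have $\sum kc_ks_k=-F_7(a)$. By Proposition \ref{reach}, go from $a$ to $0$ with integrals $s_k$, and then backwards along a path from $b$ to $0$ with integrals $s_k'$.

The resulting characteristic path $a+\tilde\gamma$ has the same endpoints as $a+\gamma$, and the same integrals of all $\theta_k$ and $\sigma_i$. These forms span the twelve forms (\ref{twelve}). So $S_H(\tilde\gamma)=g$, and $\tilde\gamma$ is singular by Lemma \ref{singular}.

\textit{The equations can be solved for generic $g$.} Take any $a\in R$ and $c=(1,0,0,0)$. By Lemma \ref{metab}, choose a loop $a+\gamma$ whose periods $\Lambda$ satisfy
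\[
(\Lambda\theta_2,\dots,\Lambda\theta_7)=(1,1,0,1,0,1),\qquad\Lambda\sigma_1=\dots=\Lambda\sigma_6=0.
\]
Then also $\Lambda\sigma_7=4\Lambda\theta_4=0$. Since $x=0$, the terms $F_i$ cancel identically in $(a,c)$, and differentiating in $a$ amounts to differentiating the forms $\sigma_i$. Modulo exact forms, $\alpha_u=3\kappa\theta_2$ and $\alpha_v=2\theta_2$. Also $\Lambda(y\alpha_u)=-2$. The Jacobian matrix of $(E_i)$ with respect to $(a,c)$ is thus
\[
\begin{pmatrix}
3\kappa&2&0&0&0&0&0\\
-2&0&0&0&0&0&0\\
*&*&2&0&0&0&0\\
*&*&*&2&0&4&0\\
*&*&*&-4&-5&0&-7\\
*&*&*&1&1&0&1\\
*&*&*&0&5&0&7
\end{pmatrix},
\]
which is invertible. By the implicit function theorem, the set of $g$ for which the equations have a solution has an interior point. By Chevalley's theorem this set is constructible, so it contains a nonempty Zariski open set.
\end{proof}

\begin{theorem}\label{corank}
On $\C^3\times\R=\R^7$ consider the distribution
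\[
\ker\big(dz-\mathrm{Re}(y\alpha+\theta_4+\theta_5)\big).
\]
It is bracket generating, and every point of $R\times\R$ is joined to the origin by a smooth singular horizontal curve.
\end{theorem}

\begin{proof}
Take $c=(1,1,0,0)$. The iterated brackets of the horizontal lifts of the coordinate fields are vertical, and their coefficients are the derivatives of all orders of the coefficients of $\mathrm{Re}\,d\beta_c$. As this is a nonzero polynomial form, the distribution is bracket generating.

Let $a\in R$. Along the path of Proposition \ref{reach} we have $\int\beta_c=s_4+s_5$. The only constraint is $4s_4+5s_5=-F_7(a)$, so this integral takes every complex value. Reverse the path and apply Lemma \ref{singular}.
\end{proof}

\section{Homogeneous Vector Fields}

The field of the previous section cannot be used in the free group. It is annihilated by the form $\alpha$ of low degree, and this imposes too many conditions on the signature. We now find fields with the same dynamics and no such defect.

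Fix $N\geq4$ and put $m=N-2$. Let $U$ be the space of closed holomorphic two-forms on $\C^3$ whose coefficients are homogeneous polynomials of degree $m$. It is identified with the holomorphic one-forms homogeneous of degree $N$, modulo exact forms. For $\omega\in U$, characteristic paths are preserved by multiplication by complex scalars.

\subsection{A Model with Affine Holonomy}

Choose distinct numbers $\zeta_0,\dots,\zeta_m$, and non-real numbers $\lambda_0,\dots,\lambda_m$ with sum $1$. Put $\nu_j=e^{-2\pi i\lambda_j}$, so that $|\nu_j|\neq1$. We require that $\nu_0^N\notin\R$. Let
\[
L_j=v-\zeta_ju,\qquad Q=\prod L_j,\qquad q(\zeta)=\prod(\zeta-\zeta_j),\qquad\rho(\zeta)=\sum\frac{\lambda_j}{\zeta-\zeta_j}.
\]
Choose a polynomial $P$ of degree at most $m$, vanishing at no $\zeta_j$, which is not of the form $(qY)'-N\rho qY$ with $Y$ affine in $\zeta$. This is possible because $m+1>2$. Define
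\[
\omega_0=d\Big(yQ\sum\lambda_j\frac{dL_j}{L_j}\Big)+u^mP(v/u)\,du\wedge dv\in U.
\]
In the coordinates $u$, $\zeta=v/u$, $Y=y/u$ we have
\[
\omega_0=\big(d(u^NqY)-u^NP\,d\zeta\big)\wedge(du/u+\rho\,d\zeta),
\]
and the corresponding field is
\begin{equation}\label{model}
V_0=u^{m-1}\Big(-u\rho q\,\partial_u+q\,\partial_\zeta+\big((N\rho q-q')Y+P\big)\partial_Y\Big).
\end{equation}

For any $\omega\in U$, on the set where $u\neq0$ and $V(\zeta)\neq0$, the leaves are the solutions of a system which expresses $dY/d\zeta$ and $d\log u/d\zeta$ as rational functions of $(\zeta,Y)$. Fix $\zeta_*\notin\{\zeta_j\}$. Solving this system along a piecewise smooth loop $c$ in $\C\setminus\{\zeta_j\}$ based at $\zeta_*$ gives a holomorphic map
\[
(u,Y)\mapsto(\chi_c(Y)u,\ h_c(Y)),
\]
the \textit{holonomy} of $c$.

For $\omega_0$ the system is
\begin{equation}\label{linear}
u'=-\rho u,\qquad(qY)'=N\rho qY+P.
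\end{equation}
So $\chi_c$ is constant and $h_c$ is an affine map with slope $\chi_c^{-N}$. A simple loop around $\zeta_j$ has $\chi_c=\nu_j$. For a fixed loop and a fixed compact set of values of $Y$, the holonomy of $\omega$ is defined when $\omega$ is near $\omega_0$, and converges uniformly as $\omega\to\omega_0$.

\begin{lemma}\label{dense}
For $\omega_0$, the maps $(u,Y)\mapsto(u,Y+b)$ are holonomies for a dense set of $b\in\C$.
\end{lemma}

\begin{proof}
Suppose that the maps $h_c$ have a common fixed point. Then (\ref{linear}) has a single valued solution $Y$. Near $\zeta_j$ there is a holomorphic solution, because the exponent $N\lambda_j-1$ is not an integer, and all other solutions are multivalued. So $Y$ is entire.

Variation of constants, with the integrating factor $\prod(\zeta-\zeta_j)^{N\lambda_j}\sim\zeta^N$, gives $qY=O(\zeta^N)$ at infinity. Thus $Y$ is affine, contrary to the choice of $P$.

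Hence two of the simple loops give affine maps with different fixed points. Their commutator is a translation by some $b\neq0$, with $\chi=1$. Conjugating it gives the translations by $\nu_0^{Nk}b$, $k\in\mathbb Z$. They generate a dense group, because $\nu_0^N$ is non-real and has modulus different from $1$.
\end{proof}

\bigskip

Let $Y_*$ be the fixed point of the holonomy of $\omega_0$ around $\zeta_0$. Let $\D$ and $\D'$ be the open discs with centre $Y_*$ and radii $1$ and $2$. If $B$ is a disc, $2B$ denotes the concentric disc of twice the radius.

\begin{lemma}\label{cover}
There are loops $c_0,\dots,c_J$ and open discs $B_1,\dots,B_J$ covering $\overline\D$, with $\overline{2B_j}\subset\D'$, such that for all $\omega$ near $\omega_0$,
\[
h_{c_0}(\overline{\D'})\subset\D,\qquad h_{c_j}(\overline{2B_j})\subset\D,\qquad|\chi_{c_j}|<\tfrac12\ \text{ on }\overline{2B_j}\qquad(j\geq1).
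\]
For such $\omega$, every point $(u,\zeta,Y)=(1,\zeta_*,Y)$ with $Y\in\D'$ is joined to $0$ by a characteristic path of length at most $C$.
\end{lemma}

\begin{proof}
The displayed conditions are open, so it suffices to arrange them for $\omega_0$. Take for $c_0$ a suitable power of the loop around $\zeta_0$. Given $Y\in\overline\D$, apply a power of this loop with $|\chi|<1/2$, and then a translation from Lemma \ref{dense} which brings the image of $Y$ back into $\D$. The same loop works on a small disc around $Y$, and finitely many such discs cover $\overline\D$.

For the last claim, follow $c_0$, and then repeatedly follow a loop $c_j$ such that the current value of $Y$ lies in $B_j$. Each step at least halves $|u|$. By homogeneity the $k$-th arc is $O(2^{-k})$ in every $C^l$ norm, so Lemma \ref{concat} applies.
\end{proof}

\subsection{Forms with Vanishing Periods}

\begin{lemma}\label{holo}
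The following holds for all $\omega$ near $\omega_0$ and $2\leq n\leq N$. Let $\phi:\D'\to\C$ be bounded. Suppose that for every loop $c$ the function
\begin{equation}\label{cocycle}
\phi-\chi_c^n\cdot\phi\circ h_c
\end{equation}
is holomorphic where it is defined. Then $\phi$ is holomorphic.
\end{lemma}

\begin{proof}
Otherwise there are $n$, a sequence $\omega_k\to\omega_0$, and non-holomorphic functions $\phi_k$ satisfying the hypothesis for $\omega_k$. For a disc $B$, let $[\phi]_B$ be the uniform distance on $B$ from $\phi$ to the holomorphic functions. The hypothesis is linear and holds for holomorphic functions. So we may assume that
\[
[\phi_k]_{\D'}=1,\qquad\sup_{\D'}|\phi_k|\leq2.
\]
Using (\ref{cocycle}) for $c_0$, we get $[\phi_k]_{\D'}\leq C[\phi_k]_\D$. Hence $[\phi_k]_\D\geq1/C$.

For $j\geq1$, the function (\ref{cocycle}) associated with $c_j$ is holomorphic and bounded by $4$ on $2B_j$. It is therefore Lipschitz on $B_j$, uniformly in $k$, and so are $\chi_{c_j}$ and $h_{c_j}$. Any two sufficiently close points of $\overline\D$ lie in a common $B_j$. Thus the modulus of continuity $w_k$ of $\phi_k$ on $\overline\D$ satisfies
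\[
w_k(\delta)\leq C\delta+\tfrac12w_k(C\delta)\quad\text{for }\delta\leq\delta_0,\qquad w_k\leq4,
\]
with $C\geq 1$ and $\delta_0$ independent of $k$. Iterating, $w_k(\delta)\leq lC^l\delta+2^{2-l}$ whenever $C^l\delta\leq\delta_0$. So the $\phi_k$ are equicontinuous on $\overline\D$.

A subsequence converges uniformly on $\overline\D$ to a function $\phi$ with $[\phi]_\D\geq1/C$. For every holonomy of $\omega_0$, the function (\ref{cocycle}) is holomorphic on $\D\cap h_c^{-1}(\D)$, as a locally uniform limit. By Lemma \ref{dense}, the distribution $\partial\phi/\partial\bar Y$ is invariant under a dense set of translations. It is therefore a constant $b$.

The loop around $\zeta_0$ now gives $b=b\,\nu_0^n\bar\nu_0^{-N}$. But $\nu_0^n\neq\bar\nu_0^N$: for $n<N$ the moduli differ, and $\nu_0^N$ is not real. So $b=0$ and $\phi$ is holomorphic on $\D$, a contradiction.
\end{proof}

\begin{proposition}\label{livsic}
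There are a nonempty open set $\mathcal V\subset U$ and an open ball $\mathcal B\subset\C^3$ such that, for every $\omega\in\mathcal V$:

(i) $V$ vanishes only at $0$;

(ii) every point of $\mathcal B$ is joined to $0$ by a characteristic path;

(iii) if a holomorphic one-form $\theta$, homogeneous of degree $n$ with $2\leq n\leq N$, has zero integral along every characteristic loop based at $0$, then $\theta(V)=V(f)$ for a homogeneous polynomial $f$ of degree $n$.
\end{proposition}

\begin{proof}
Property (i) is Zariski open in $U$, and it holds for the divergence free field $(x_2^m,x_3^m,x_1^m)$. So it is enough to prove (ii) and (iii) for all $\omega$ near $\omega_0$.

\textit{Step 1.} Let $\mathcal O_\omega$ be the cone of points which can be joined, inside a leaf, to the transversal $\{u\neq0,\ \zeta=\zeta_*,\ Y\in\D\}$. By transversality, the condition $x\in\mathcal O_\omega$ is open in $(x,\omega)$. By Lemma \ref{cover}, every point of $\mathcal O_\omega$ is joined to $0$. This gives (ii).

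Moreover $\mathcal O_{\omega_0}$ contains $\{Q\neq0\}$. For points with $u\neq0$ this follows from (\ref{linear}) and Lemma \ref{dense}. At a point with $u=0$ and $Q\neq0$ we have $V_0(u)=-Q\sum_j\lambda_ju/L_j\cdot 1/u\neq0$, where the right side is understood as $-Q\sum_j\lambda_j/L_j=-Q/v$. So the leaf enters $\{u\neq0\}$.

Let $\theta$ be as in (iii). For $x$ joined to $0$ by a characteristic path, put $f(x)=\int_0^x\theta$. By assumption this does not depend on the path, and $f(tx)=t^nf(x)$ for $t\in\C\setminus\{0\}$.

The function $\phi(Y)=f(1,\zeta_*,Y)$ is bounded on $\D'$ by Lemma \ref{cover}. The function (\ref{cocycle}) is minus the integral of $\theta$ along the lift of $c$, which is holomorphic in $Y$. By Lemma \ref{holo}, $\phi$ is holomorphic. Integrating along leaves, we see that $f$ is holomorphic on $\mathcal O_\omega$, and $V(f)=\theta(V)$ there.

\textit{Step 2.} We extend $f$ to the cone over a neighbourhood of the projective line $\Pi=\{y=0\}$. Only the points $\zeta=\zeta_j$ of $\Pi$ need attention.

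The line $\zeta=\zeta_j$ is invariant for $V_0$. On it, the coefficient of $\partial_Y$ in (\ref{model}) is
\[
u^{m-1}q'(\zeta_j)(N\lambda_j-1)(Y-Y_j),
\]
where $Y_j\neq0$ because $P(\zeta_j)\neq0$. Near the circle $|Y-Y_j|=|Y_j|$ in this line, we may use $Y$ as the parameter on the leaves. Going once around the circle gives a return map $(u,\zeta)\mapsto(\chi(\zeta)u,h(\zeta))$ of the plane $Y=0$, defined for $\zeta$ near $\zeta_j$. It fixes $\zeta_j$, and by (\ref{model})
\[
h'(\zeta_j)=e^{\pm2\pi i/(N\lambda_j-1)},\qquad\chi(\zeta_j)=e^{\mp2\pi i\lambda_j/(N\lambda_j-1)},\qquad h'(\zeta_j)=\chi(\zeta_j)^{-N}.
\]
Since $\lambda_j$ is not real, we can choose the orientation so that $|h'(\zeta_j)|>1$ and $|\chi(\zeta_j)|<1$.

Choose small closed discs $\Delta_j\subset\Pi$ centred at $\zeta_j$, and $\epsilon>0$, with these properties. On $\Delta_j$ the map $h$ expands distances by at least $1+\epsilon$, and $|\chi|\leq1-\epsilon$. The sets $\Delta_j\cup h(\Delta_j)$ are pairwise disjoint. After decreasing $\epsilon$, all this persists for $\omega$ near $\omega_0$. For such $\omega$, the cone over the compact set $\Pi_0=\Pi\setminus\bigcup\mathrm{int}\,\Delta_j$ lies in $\mathcal O_\omega$.

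Since $h$ expands, at most one point of $\Delta_j$ has its whole forward orbit in $\Delta_j$. Every other orbit reaches $\Pi_0$. So $f(1,\zeta,0)$ is holomorphic on $\Delta_j$ minus at most one point. It is bounded there, by iteration of
\[
|f(1,\zeta,0)|\leq C+(1-\epsilon)|f(1,h(\zeta),0)|.
\]
The singularity is therefore removable. The leaves are transverse to $Y=0$ near this point, so solving $V(f)=\theta(V)$ in a flow box extends $f$ holomorphically to the cone over a neighbourhood of it.

\textit{Step 3.} Now $f$ is holomorphic and homogeneous on the cone over a neighbourhood of $\Pi$. In the original coordinates, $(u,v)\mapsto f(u,v,1)$ is holomorphic outside a ball of $\C^2$ and is $O((|u|+|v|)^n)$ at infinity. By the theorems of Hartogs and Liouville it is a polynomial of degree at most $n$. So $f$ agrees on an open set with a homogeneous polynomial, which satisfies $V(f)=\theta(V)$ identically.
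\end{proof}

\section{On the Sard Conjecture for the Signature}

Fix $d\geq6$ and $N\geq4$, and keep the notation of the previous section. Let $\mathcal A$ be the complex vector space of real affine maps $\R^d\to\C^3$. Write $\R^d=\C^3\times\R^{d-6}$, with coordinates $(x,w)$, and let $\pi(x,w)=x$.

\subsection{Signatures of Characteristic Paths}

Let $\omega\in\mathcal V$. A smooth path in $\R^d$, flat at both ends, will be called characteristic if its projection by $\pi$ is. Let $\mathcal C$ be the complex span of the forms $\ell\cdot i_e\omega$ and their conjugates, where $e\in\C^3$ and $\ell$ is a complex valued affine function on $\R^d$. These forms vanish along characteristic paths. The space $\mathcal C$ is the sum of its homogeneous parts, which have degrees $N-1$ and $N$.

\begin{lemma}\label{annihilator}
Let $\theta$ be a complex valued polynomial one-form on $\R^d$ of degree at most $N$. If its integral vanishes along every characteristic loop based at $0$, then $\theta$ is the sum of an element of $\mathcal C$ and an exact form.
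\end{lemma}

\begin{proof}
By Proposition \ref{livsic}(i), the components of $V$ form a regular sequence, so all relations between them are Koszul relations. In other words,
\begin{equation}\label{koszul}
\text{a holomorphic polynomial one-form annihilating $V$ equals $i_Z\omega$}
\end{equation}
for a polynomial vector field $Z$. In particular, if its coefficients have degree at most $m$, it equals $i_e\omega$ for a constant $e$. It is zero if they have degree less than $m$.

By dilating loops we may assume that $\theta$ is homogeneous, of degree $n\geq2$. The coefficients of $\Omega=d\theta$ have degree at most $m$. Take a small loop in the preimage of a leaf, near a point above $\mathcal B$. Joining it to $0$ by a characteristic path and its reverse shows that its integral is zero. So $\Omega$ vanishes on every pair of the vectors $V,\bar V,\partial_{w_j}$. This holds above $\mathcal B$, and hence identically as polynomials in $x,\bar x,w$.

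The $dx$-part of $i_{\partial_{w_j}}\Omega$ annihilates $V$. Expanding it in monomials of $(\bar x,w)$ and using (\ref{koszul}), we find that it equals $i_{e_j}\omega$ for a constant $e_j$. The $d\bar x$-part is treated likewise. Subtract from $\theta$ the forms $w_j\,i_{e_j}\omega$ and their antiholomorphic analogues. Then $i_{\partial_{w_j}}\Omega=0$ for all $j$, and since $\Omega$ is closed it is a form on $\C^3$.

Let $\sum a_{ij}\,dx_i\wedge d\bar x_j$ be the $(1,1)$-part of $\Omega$. Then $\sum a_{ij}V_i\bar V_j=0$. The same holds for the part of $(a_{ij})$ of bidegree $(r,s)$ in $(x,\bar x)$, where $r+s\leq m$. If $r<m$, then (\ref{koszul}) gives $\sum_ja_{ij}\bar V_j=0$ for each $i$. By the conjugate of (\ref{koszul}), this part vanishes unless $(r,s)=(0,m)$, and then it has the form $\sum dx_i\wedge\overline{i_{e_i}\omega}$. The case $(r,s)=(m,0)$ is symmetric. Subtracting forms $x_i\,\overline{i_e\omega}$ and $\bar x_j\,i_e\omega$ from $\theta$, we may assume that the $(1,1)$-part is zero.

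Now $\Omega$ is the sum of a closed holomorphic and a closed antiholomorphic form. So $\theta=\theta'+\overline{\theta''}$ modulo exact forms, with $\theta',\theta''$ holomorphic of degree $n$. Multiplying a loop by $e^{it}$ multiplies the integrals of $\theta'$ and $\overline{\theta''}$ by $e^{int}$ and $e^{-int}$. Hence both have vanishing periods.

By Proposition \ref{livsic}(iii), $\theta'-df$ annihilates $V$ for some homogeneous polynomial $f$ of degree $n$. By (\ref{koszul}) it equals $i_Z\omega$ with $Z$ of degree at most one, so it belongs to $\mathcal C$. The same applies to $\theta''$.
\end{proof}

\begin{proposition}\label{realize}
Let $\omega\in\mathcal V$ and let $\Phi\in\mathcal A$ be onto. Let $\gamma$ be a path of finite energy in $\R^d$ such that $\Phi(\gamma_0),\Phi(\gamma_1)\in\mathcal B$ and
\begin{equation}\label{constraints}
\int_\gamma\omega_\Phi(\Psi,d\Phi)=0\qquad\text{for all }\Psi\in\mathcal A.
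\end{equation}
Then there is a smooth path $\tilde\gamma$, with the same starting point and the same signature $S_N$, such that $\Phi\circ\tilde\gamma$ is characteristic.
\end{proposition}

\begin{proof}
After an affine change of coordinates, $\Phi=\pi$. Then (\ref{constraints}) says that every form in $\mathcal C$ has zero integral along $\gamma$.

Let $K\subset G'$ be the set of signatures of characteristic loops based at $0$. It is a subgroup invariant under dilations, so $K=\exp\mathfrak k$ with $\mathfrak k$ graded. By Lemma \ref{annihilator}, the subspace $I(K)$ is the annihilator of $\mathcal C$.

In particular, by Lemma \ref{metab}, $\mathfrak k_j+(\g''\cap\g_j)=\g_j$ for $2\leq j\leq N-2$. Now $\g''\cap\g_j$ is spanned by the spaces $[\g_r,\g_{j-r}]$ with $2\leq r\leq j-2$. By induction, $\mathfrak k_j=\g_j$ for $2\leq j\leq N-2$, and it follows that $\g''\subset\mathfrak k$. Hence $K$ consists of the signatures of \textit{all} loops based at $0$ whose periods vanish on $\mathcal C$.

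Choose characteristic paths $\eta$ from $0$ to $\gamma_0$, and $\eta'$ from $\gamma_1$ to $0$. The loop formed by $\eta,\gamma,\eta'$ has zero periods on $\mathcal C$. So it has the same signature as some characteristic loop $\eta''$. Let $\tilde\gamma$ be the reverse of $\eta$, followed by $\eta''$, followed by the reverse of $\eta'$.
\end{proof}

\subsection{Solving the Constraints}

It remains to satisfy (\ref{constraints}) for an open set of signatures, by varying $\Phi$ and $\omega$. For a $3\times3$ complex matrix $M$, let $L_M:U\to U$ be the Lie derivative along the field $Mx$.

\begin{lemma}\label{stabilizer}
Every nonempty open subset of $U$ contains a form $\omega$ for which there is $\Lambda_0\in U^*$ such that $\Lambda_0(L_M\omega)=0$ for all $M$, and $\Lambda_0\circ L_M\neq0$ for all $M\neq0$.
\end{lemma}

\begin{proof}
We first show that $L_M$ has rank at least $9$ for $M\neq0$. For scalar $M$ it is invertible, and $\dim U=(m+1)(m+3)\geq15$. Any other $M$ has the entry $M_{13}=1$ in a suitable basis. Conjugate it by $\mathrm{diag}(s,1,s^{-1})$, divide by $s^2$, and let $s\to\infty$. The limit is a nilpotent matrix of rank one, so by semicontinuity it suffices to treat the field $x_2\partial_{x_1}$.

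Let $SL_2$ act on $(x_1,x_2)$, and let $S^k$ be its irreducible representation of dimension $k+1$. Sorting one-forms by their degree in $x_3$, modulo exact forms, gives
\[
U=S^m\oplus\bigoplus_{k=0}^m(S^k\otimes S^1).
\]
A nonzero nilpotent element has rank $k$ on $S^k$. Hence its rank on $U$ is $m+1+\sum_{k=1}^m2k=(m+1)^2\geq9$.

Put $n=\dim U$. Consider the pairs $(M,\Lambda_0)$ with $M\neq0$ and $\Lambda_0\circ L_M=0$. Here $M$ lies in the hypersurface $\det L_M=0$, so these pairs form a set of dimension at most $8+(n-9)=n-1$. Let $\Sigma_s$ be the set of $\Lambda_0$ for which $\{M:\Lambda_0\circ L_M=0\}$ has dimension $s$. Then $\dim\Sigma_s+s\leq n-1$ for $s\geq1$.

Now consider the pairs $(\omega,\Lambda_0)$ with $\Lambda_0(L_M\omega)=0$ for all $M$. For fixed $\Lambda_0\in\Sigma_s$, the admissible $\omega$ form a space of dimension $n-9+s$. So the pairs with $s\geq1$ form a set of dimension at most $2n-10$. But the pairs with $\omega$ in a given nonempty open set form a set of dimension at least $2n-9$. One of them must have $s=0$.
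\end{proof}

\bigskip

For $\omega\in U$, let $\beta$ be a homogeneous holomorphic primitive. For a complex linear functional $\Lambda$ on the complexification of $\mathcal W$, let $\Xi_\Lambda(\Phi,\omega)\in\mathcal A^*$ be the differential at $\Phi$ of the holomorphic polynomial $\Phi\mapsto\Lambda(\Phi^*\beta)$. By Cartan's formula,
\begin{equation}\label{xi}
\Xi_\Lambda(\Phi,\omega)\cdot\Psi=\Lambda\big(\omega_\Phi(\Psi,d\Phi)\big).
\end{equation}

\begin{proposition}\label{submersion}
There are $\omega\in\mathcal V$ and a real functional $\Lambda\in\mathcal W^*$ such that $\Xi_\Lambda:\mathcal A\times U\to\mathcal A^*$ vanishes at $(\pi,\omega)$ and is a submersion there.
\end{proposition}

\begin{proof}
Put $t_0=1$ and $(t_1,\dots,t_{d-3})=(\bar x,w)$. Then $\mathcal A$ is the direct sum of the maps $Mx$ and the spaces $t_a\C^3$, $0\leq a\leq d-3$. The complexification of $\mathcal W$ is graded by the degree in $x$ and the degrees in $t_1,\dots,t_{d-3}$, differentials included.

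Write $\omega_{ij}=\omega(e_i,e_j)$ and $\mathbf 1=(1,1,1)$. Consider the two symmetric matrices
\[
J=\big(\partial_i\partial_j\omega_{13}(\mathbf 1)\big),\qquad J'=\tfrac12\big(\partial_j\omega_{i3}(\mathbf 1)+\partial_i\omega_{j3}(\mathbf 1)\big).
\]
The coefficients $\omega_{13},\omega_{23}$ of an element of $U$ can be prescribed freely. The choice $\omega_{13}=x_1^m+x_2^m+x_3^m$ makes $J$ invertible. The choice $\omega_{13}=x_1^m$, $\omega_{23}=x_3^m$ makes $J'$ invertible. So both are invertible on a dense open subset of $U$. Take $\omega$ in this subset and in $\mathcal V$, together with $\Lambda_0$, as in Lemma \ref{stabilizer}.

We first define a complex functional $\Lambda$.
\begin{itemize}
\item On forms of degree $N$ in $x$ alone, it is $\Lambda_0$.
\item On forms $\theta$ of degree $N-2$ in $x$ alone, it is $d\theta(e_1,e_3)$ evaluated at $\mathbf 1$.
\item A form of degree $N-2$ in $x$ and degree $2$ in $t_a$, $a\geq1$, is equivalent modulo exact forms to $t_a^2\theta$ for a unique one-form $\theta$ in $x$. We send it to $\theta(e_3)$ evaluated at $\mathbf 1$.
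\item On all other graded pieces, it is zero.
\end{itemize}

The first variation of $\Phi^*\beta$ at $\pi$ in the direction $Mx$ is $L_M\beta$. In a direction $t_ae$ it has degree $N-1$ in $x$. So $\Xi_\Lambda(\pi,\omega)=0$.

Restrict the differential of $\Xi_\Lambda$ to variations of $\omega$ and variations of $\Phi$ in the spaces $t_a\C^3$. By the grading, the resulting matrix is block diagonal.

The block for $\Psi=Mx$ sends $\omega'\in U$ to the functional $M\mapsto\Lambda_0(L_M\omega')$. It is onto by the choice of $\Lambda_0$. The block for $t_0\C^3$ is $\Lambda(\partial_i\partial_j\beta)=J$. For $a\geq1$, the second variation in the directions $t_ae,t_ae'$ is
\[
t_a^2\,\partial_e\partial_{e'}\beta+\big(\partial_e\beta(e')+\partial_{e'}\beta(e)\big)\,t_a\,dt_a.
\]
Modulo exact forms this equals $\frac12t_a^2(i_e\partial_{e'}\omega+i_{e'}\partial_e\omega)$, so the block is $J'$. Hence $\Xi_\Lambda$ is a submersion at $(\pi,\omega)$.

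Finally we make $\Lambda$ real. Put $\bar\Lambda(\theta)=\overline{\Lambda(\bar\theta)}$. This functional vanishes on forms of degree less than $N-2$ in $\bar x$. The first variations have degree at most $1$ in $\bar x$, and $N\geq4$. So $\Xi_{s\Lambda+s'\bar\Lambda}(\pi,\omega)=0$ for all $s,s'\in\C$.

Some maximal minor of the differential is a polynomial in $(s,s')$ which is nonzero at $(1,0)$. It is therefore nonzero at some point $(s,\bar s)$, and $s\Lambda+\bar s\bar\Lambda$ is real.
\end{proof}

\subsection{The Critical Values}

\begin{theorem}\label{main}
Let $d\geq6$ and $N\geq4$. There is a nonempty open subset of $G^N(\R^d)$ every point of which is the signature of a smooth singular path. In particular, the Sard conjecture fails in $G^N(\R^d)$.
\end{theorem}

\begin{proof}
Let $\omega^*$ and $\Lambda$ be given by Proposition \ref{submersion}, and fix $a\in\pi^{-1}(\mathcal B)$. By Lemma \ref{metab} there is a loop $a+\gamma^*$, based at $a$, with periods $\Lambda$. Put $g^*=S_N(\gamma^*)$.

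For $g=S_N(\gamma)$ define $\Xi(g,\Phi,\omega)\in\mathcal A^*$ by
\[
\Xi(g,\Phi,\omega)\cdot\Psi=\int_{a+\gamma}\omega_\Phi(\Psi,d\Phi).
\]
The integrand has degree at most $N$, so this depends only on $g$ and is smooth in all variables. By (\ref{xi}), $\Xi(g^*,\cdot,\cdot)=\Xi_\Lambda$. By the implicit function theorem, for every $g$ near $g^*$ there is $(\Phi,\omega)$ near $(\pi,\omega^*)$ with $\Xi(g,\Phi,\omega)=0$.

If $g$ is close enough to $g^*$, then $\omega\in\mathcal V$, the map $\Phi$ is onto, and both $\Phi(a)$ and $\Phi(a+\gamma_1)$ lie in $\mathcal B$. Proposition \ref{realize} gives a smooth path $a+\tilde\gamma$ with $S_N(\tilde\gamma)=g$ whose image under $\Phi$ is characteristic. The form $\mathrm{Re}\,\Phi^*\beta$ is not closed, so $\tilde\gamma$ is singular by Lemma \ref{singular}.
\end{proof}

\subsection{The Enhanced Brownian Motion}

Let $\mathbf B$ denote the Stratonovich lift of $d$-dimensional Brownian motion to $G^N(\R^d)$.

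\begin{corollary}\label{bm}
If $d\geq6$ and $N\geq4$, then with positive probability $\mathbf B_1=S_N(h)$ for some smooth singular path $h$. For the horizontal lift of six dimensional Brownian motion to the group $H$, or to the space $\R^7$ of Theorem \ref{corank}, the position at time $1$ is almost surely a critical value of the endpoint map.
\end{corollary}

\begin{proof}
By the support theorem \cite{FV,FVb}, the support of $\mathbf B_1$ is the closure of $S_N(W^{1,2})$, which is the whole group. So the open set of Theorem \ref{main} has positive probability.

In the other two cases the law at time $1$ has a density, by H\"ormander's theorem. It does not charge the null sets excluded in Theorems \ref{explicit} and \ref{corank}.
\end{proof}

\end{document}
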